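\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CG}{\mathcal G}
\newcommand{\CS}{\mathcal S}
\newcommand{\CA}{\mathcal A}
\newcommand{\eps}{\epsilon}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Infinitely many periodic orbits on almost all levels]
{Infinitely many periodic orbits on almost all levels near a symplectic
submanifold of codimension two}
\author{Claude}
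\date{Autonomous unpublished manuscript}

\begin{abstract}
By the relative almost existence theorem of Ginzburg and G\"urel, almost every
low level of a function with a minimum along a closed symplectic submanifold
carries a contractible periodic orbit. We prove that almost every low level
carries infinitely many such orbits when the submanifold has positive
dimension, has codimension two, and satisfies an asphericity condition. The
result holds in all dimensions. The minimum and the orbits may be degenerate,
and the levels need not be stable or of contact type. The theorem contains the
Conley conjecture for closed symplectically aspherical manifolds. An explicit
example shows that ``almost every'' cannot be replaced by ``every''.
\end{abstract}

\maketitle

\section{Introduction}

A regular energy level of a Hamiltonian system may have no periodic orbits,
but in many symplectic manifolds such levels are rare. For proper functions on
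$\R^{2n}$ this is the almost existence theorem of Hofer, Zehnder and Struwe,
\cite{HZ,St}. Ginzburg and G\"urel, \cite{GG04}, proved a relative version.
Suppose that a function $F$ on a geometrically bounded symplectically
aspherical manifold $W$ has its minimum, equal to zero, along a closed
symplectic submanifold $M$. Then the level $F=e$ carries a contractible
periodic orbit for almost all small $e>0$. The minimum may be arbitrarily
degenerate, so there is no restriction on the shape of the levels.

In this paper we replace one orbit by infinitely many when $M$ has positive
dimension and codimension two. The hypotheses involve only $M$ and its normal
bundle. They hold, for instance, whenever $M$ or $W$ has contractible universal
cover. More precisely, almost every low level either has infinitely many orbits
linking $M$ once, or has a new orbit linking $M$ exactly $k$ times for every
large prime $k$.

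The theorem of \cite{GG04} has been improved in other directions. The
conditions on $W$ were relaxed by Schlenk, \cite{Sc}, and removed by Lu,
\cite{Lu}. For Morse--Bott minima, and under conditions on the first Chern
class, all low levels carry periodic orbits, \cite{GG09,Us}. The same is now
known for all non-zero magnetic fields on closed manifolds, \cite{ABM}. These
theorems provide one orbit on a level.

Infinitely many orbits are known to exist on levels with additional structure.
For the suspension of a Hamiltonian diffeomorphism of a symplectically
aspherical manifold this is the Conley conjecture. It was proved by Salamon and
Zehnder in the weakly non-degenerate case, \cite{SZ}, by Hingston for tori,
\cite{Hi}, and by Ginzburg in general, \cite{Gi}. Closest to the present paper
are its analogues for Reeb flows on prequantization bundles, due to Ginzburg,
G\"urel and Macarini under an index condition, \cite{GGM}, and to Ginzburg and
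Shon for non-degenerate forms, \cite{GS}. The paper \cite{GGM} also treats low
levels of non-vanishing magnetic fields on surfaces of higher genus, and exact
magnetic flows on surfaces are treated in \cite{AMMP}. For Hamiltonians with no
such structure, Prasad found two orbits on almost every compact regular level
in $\R^4$, \cite{Pr}, by methods specific to that dimension.

Our result has limits. It fails for $M=S^2$, and for tori it can fail on a
sequence of levels converging to $M$. We do not know whether it extends to
aspherical submanifolds of higher codimension, where the linking number is not
available.

The proof has two parts. In the first we associate to each class in the
filtered Floer homology of the complement of $M$ a monotone function of the
energy, the action at which the class dies. Countably many such functions
suffice. Hence Struwe's differentiability argument applies to all of them on a
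single set of levels of full measure, and the class may be chosen after the
level is fixed. In the second part we follow the scheme of \cite{SZ,Hi,Gi}: a
level with too few orbits contains a symplectically degenerate maximum, and
such an orbit forces new ones. (See \cite{GHHM} for the case of Reeb flows.) As
in \cite{BPS,GG04,Gi}, we squeeze a Hamiltonian between two models. Since the
level is not a graph, we need models that are constant outside a small
neighborhood of a single orbit.

The results are stated in Section \ref{sec:main}. Section \ref{sec:prelim}
sets up Floer homology and coordinates near a periodic orbit. The main theorem
is proved in Section \ref{sec:proof}, and the exceptional levels are
constructed in Section \ref{sec:example}.

\section{Multiplicity of periodic orbits on almost all levels}
\label{sec:main}

\subsection{The main theorem}
Let $M$ be a closed connected symplectic submanifold of dimension $2m>0$ and
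codimension two in a symplectic manifold $(W,\omega)$. Denote by $L$ its normal
bundle and by $S$ the unit circle bundle of $L$. The \emph{meridian} is the
class of a fiber in $\pi_1(S)$. We impose two conditions:
\begin{itemize}
\item[(A1)] $[\omega]$, $c_1(TM)$ and $c_1(L)$ vanish on $\pi_2(M)$;
\item[(A2)] the meridian is not a proper power in $\pi_1(S)$.
\end{itemize}
When $W$ is symplectically aspherical, as in \cite{GG04}, condition (A1) says
that $M$ is symplectically aspherical too. It implies that the meridian has
infinite order.

\begin{Example}
Given (A1), condition (A2) holds if $L$ is trivial or $\pi_1(M)$ is torsion
free. Thus both conditions hold if the universal cover of $M$ is contractible.
They also hold for every $M$ if the universal cover of $W$ is contractible.
Indeed, $L$ extends to a line bundle over $W$, while $\pi_2(W)=0$ and
$\pi_1(W)$ is torsion free.
\end{Example}

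All functions are $C^\infty$-smooth. Periodic orbits may be multiply covered,
and two of them are \emph{geometrically distinct} if their images differ.

\begin{Theorem}
\label{thm:main}
Assume {\rm (A1)} and {\rm (A2)}. Let $F$ vanish on $M$ and be positive on the
rest of a neighborhood of $M$. Then, for almost all small $e>0$, the level
$F=e$ carries infinitely many geometrically distinct periodic orbits that are
contractible in $W$.
\end{Theorem}

We derive this from a more precise statement. It concerns a \emph{tube} $U$
around $M$, defined in Section \ref{sec:tubes}; all small symplectic tubular
neighborhoods are tubes. Let $x$ be a loop in $U\smallsetminus M$ that bounds a
disk in $U$. Its \emph{area} $A(x)$ is the symplectic area of the disk, and its
\emph{linking number} $\lk(x)$ is the intersection number of the disk with $M$.
By (A1), neither depends on the disk. By (A2), periodic orbits with linking
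number one are simple.

\begin{Theorem}
\label{thm:primes}
Assume {\rm (A1)} and {\rm (A2)}. Let $F$ be a function on a tube $U$, and let
$E$ be an open interval such that $F|_M<e$ and $D_e=\{F\leq e\}$ is compact for
all $e\in E$. Then the following holds for almost all $e\in E$.
\begin{enumerate}
\item The level $F=e$ carries a periodic orbit with linking number one.
\item If there are only finitely many such orbits, then for every sufficiently
large prime $k$ the level carries a periodic orbit with linking number $k$ that
is not an iterate of one of them.
\end{enumerate}
\end{Theorem}

The iterates of a simple orbit that are contractible in $U$ are the multiples
of a least one. Since $k$ is prime, the orbit in (2) is this least iterate.
Different primes therefore give geometrically distinct orbits, and Theorem
\ref{thm:main} follows.

\subsection{Applications}
When all levels have the same characteristic foliation, the conclusion holds
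for each of them. For example, let $L$ be trivial, let $(r,\theta)$ be
action--angle coordinates on the fiber, and let $F=r+H_\theta$ for $r\geq1$,
where $H_\theta$ is a one-periodic Hamiltonian on $M$. For large $e$, Theorem
\ref{thm:primes} is then the Conley conjecture for symplectically aspherical
manifolds, \cite{Gi}. For contact forms we obtain the following statement, with
no condition on indices or degeneracy; cf.\ \cite{GGM,GS}.

\begin{Corollary}
Let $(S,\ker\alpha)$ be a prequantization bundle over a closed symplectically
aspherical manifold of positive dimension, and assume {\rm (A2)}. Then every
contact form $f\alpha$ with $f>0$ has infinitely many simple closed Reeb
orbits.
\end{Corollary}

Here we take $\omega=d((1+r)\alpha)$ and $F=(1+r)/f$ for $r\geq 1$. In both
examples the tube can be taken arbitrarily large.

\subsection{Counterexamples}
Condition (A1) cannot be omitted. On $S^2\times\R^2$ take $F=r/(2+z)$, where
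$z$ is the height function on the unit sphere. The level $F=e$ is the
suspension of a rotation through an angle proportional to $e$. For all but
countably many $e>0$ it has exactly two simple periodic orbits.

Exceptional levels also occur. The examples in \cite{GG04} with a symplectic
minimum of positive dimension have $M=\mathbb{CP}^n$, and it is suggested there
that aspherical examples should exist as well.

\begin{Proposition}
\label{prop:example}
Let $M=T^{2m}$ carry a translation-invariant symplectic form, and let
$W=M\times\R^2$. There is a function $F\geq0$, vanishing exactly on $M\times0$,
with regular values $e_j\to0+$ whose levels carry no contractible periodic
orbits. For $m\geq2$ and a suitable form, these levels carry no periodic orbits
at all.
\end{Proposition}

\section{Preliminaries}
\label{sec:prelim}

\subsection{Tubes and conventions}
\label{sec:tubes}
We write $S^1=\R/\Z$ and define Hamiltonian vector fields by
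$i_{X_G}\omega=-dG$. Let $\sigma=\omega|_M$, let $r=\pi|z|^2$ on $L$, and let
$\alpha$ be a connection form on $S$ with integral one over the fibers. We
regard $d\alpha$ as a form on $M$. A \emph{tube} is a set $U=\{r<R\}$ with the
form
$$
\omega=\sigma+d(r\alpha),
$$
where we require that a single almost complex structure $J_M$ on $M$ be tamed
by $\sigma+r\,d\alpha$ for all $r\in[0,R]$. By the symplectic neighborhood
theorem, $M$ has arbitrarily small neighborhoods of this kind in $W$.

Set $P=U\smallsetminus M=S\times(0,R)$. The bundle $TP$ is the sum of the
pull-back of $TM$ and a plane bundle trivialized by $\partial_r$. Along a loop
contractible in $U$, we trivialize the first summand by means of a spanning
disk. This \emph{standard framing} is compatible with homotopies and
iterations, by (A1). We use it to define the Conley--Zehnder index and the mean
index $\Delta$. On $\R^{2m}$ let $\rho(w)=\pi|w|^2$. The indices are normalized
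so that, for $l\notin\Z$, the origin has index $m(2\lfloor l\rfloor+1)$ and
mean index $2ml$ as a one-periodic orbit of $l\rho$.

Let $\CG$ be the space of functions on $P$ that are locally constant outside a
compact set. Fix $k\geq1$. By an \emph{orbit} of $G\in\CG$ we mean a
one-periodic orbit that is contractible in $U$ and has linking number $k$. Its
action is
$$
\CA_G(x)=A(x)-\int_0^1G(x(t))\,dt;
$$
the sign is opposite to that in \cite{GG04}. The set $\CS(G)$ of actions of
orbits is compact and nowhere dense; see \cite{HZ}.

\subsection{Floer homology}
Collapsing the fibers of $S$ at $r=0$ and $r=R$ compactifies $P$ to a
symplectic sphere bundle $\bar P\to M$ with two sections $M_0$ and $M_R$. The
horizontal lift of $J_M$ and the complex structure of the fibers define a tame
almost complex structure $J_0$ on $\bar P$, for which both sections are
holomorphic. We use Floer data on $P$ with $J=J_0$ and with locally constant
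Hamiltonians outside a compact set. By (A1) there are no holomorphic spheres in
$P$. The following lemma is therefore all that needs to be added to the usual
construction.

\begin{Lemma}
For a compact family of such data, the Floer and continuation trajectories in
$P$ with linking number $k$ and bounded energy stay in a compact set.
\end{Lemma}

\begin{proof}
Suppose that the minima of $r\circ u_n$ tend to zero; the other end is treated
in the same way. After translations, they are attained at points $(0,t_n)$. A
subsequence converges in $\bar P$, modulo bubbling, to a solution $u$. By (A1),
a sphere of area $dR$ has intersection number $d$ with each section. If a
section does not contain $u$, then its intersections with $u$ are isolated and
positive. Since the $u_n$ miss this section, conservation of local intersection
numbers shows that there are no bubbles and that $u$ misses it too. At least
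one section does not contain $u$, so there are no bubbles. Thus $u$ meets
$M_0$, and hence lies in $M_0$. It extends to a holomorphic sphere in $M$ and
is therefore constant.

In a unitary trivialization of $L$, the normal components $z_n$ of $u_n$
satisfy $\bar\partial z_n+a_nz_n=0$, where $a_n\to0$ on compact sets. The
functions $z_n(0,t_n)/z_n$ have modulus at most one and equal one at $(0,t_n)$.
By elliptic estimates and the maximum principle, a subsequence converges to the
constant $1$. Hence $z_n(0,\cdot)$ has winding number zero for large $n$,
contrary to $k\geq1$.
\end{proof}

We obtain finite-dimensional graded $\Z_2$-vector spaces $\HF^{(a,b)}(G)$ for
$a<b$ outside $\CS(G)$, and we write $\HF^{<b}=\HF^{(-\infty,b)}$. We use the
following standard properties; see \cite{BPS} for (F1), \cite{SZ} for (F2),
\cite{Gi,GG10,McL} for local homology, and \cite{CFHW,Po} for the Morse--Bott
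calculations.

\begin{itemize}
\item[(F1)] Each triple $a<b<c$ gives a long exact sequence. For $G\leq G'$
there are functorial continuation maps $\HF^{(a,b)}(G)\to\HF^{(a,b)}(G')$
commuting with these sequences. For $G'=G+t$, this is the natural map to
$\HF^{(a+t,b+t)}(G)$. The homology is constant along a path of Hamiltonians
whose spectra avoid $a$ and $b$. If the path is increasing, the isomorphism is
the continuation map.

\item[(F2)] If $\HF_j^{(a,b)}(G)\neq0$, then some orbit with action in $(a,b)$
has $|\Delta-j|\leq m+1$. The same holds for the local homology in (F3), and
the inequality can be taken strict unless all Floquet multipliers of the orbit
equal one.

\item[(F3)] An isolated compact set $X$ of orbits with action $c$ has local
homology $\HF^{\loc}(G,X)$. For small $\nu$ this is a direct summand of
$\HF^{(c-\nu,c+\nu)}(G)$, and it is the whole group if no other orbit has
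action in this interval. It is constant along paths for which $X$ remains a
uniformly isolated set of orbits with action $c$. For an increasing path of
this kind and small $\nu$, the continuation map respects the splittings and is
an isomorphism on this summand. (The splittings exist because a trajectory
crossing the boundary of an isolating neighborhood has energy bounded below.)

\item[(F4)] Suppose that $h'=k$ and $h''\neq0$ at some point. For $G=h(r)$, the
corresponding level has local homology $H_*(S;\Z_2)$. Its top class has degree
$m+1$ if $h''>0$ and degree $m$ if $h''<0$. For $h(y)$ on $T^*S^1$ with
$h''>0$, the corresponding circle contributes $\Z_2$ in degrees $0$ and $1$.
Local homology satisfies the K\"unneth formula. For an isolated critical point
of a $C^2$-small function on $\R^{2m}$, it vanishes in degrees above $m$, and
it is non-zero in degree $m$ exactly when the point is a strict local minimum.
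\end{itemize}

Since the zero Hamiltonian has no orbits, (F1) gives $\HF^{<b}(G)=0$ for large
$b$.

\subsection{Charts near a periodic orbit}
\label{sec:charts}
Let $e$ be a regular value, $D=D_e$ and $\Sigma=\partial D$. Let $x$ be a
periodic orbit on $\Sigma$ with linking number one, and let $\psi$ be the germ
at $0\in\R^{2m}$ of its return map. Take any germ of a one-periodic Hamiltonian
$H_\theta(w)$ with time-one map $\psi$ and with $H_\theta(0)=0$ and
$dH_\theta(0)=0$. Since $x$ is simple, its neighborhood in $\Sigma$ is the
suspension of $\psi$. The neighborhood theorem for hypersurfaces gives
coordinates $(w,\theta,y)\in\R^{2m}\times S^1\times\R$ near $x=\{w=0,\,y=0\}$
in which
$$
\omega=\omega_0+dy\wedge d\theta,\qquad D=\{y+H_\theta(w)\leq0\}.
$$
We call this a \emph{chart} at $x$. Translations in $y$ identify the flows on
the levels of $y+H$.

If $d\psi(0)$ is unipotent, there is a preferred choice of $H$. Let $f$, with
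$f(0)=0$, be the midpoint generating function of $\psi$. Thus $\psi=\psi_1$,
where
$$
\psi_t\big(z-\tfrac t2X_f(z)\big)=z+\tfrac t2X_f(z).
$$
The matrix $dX_f(0)$ is nilpotent. Hence the germs $\psi_t$ are defined for all
$t\in[0,1]$, and $d\psi_t(0)$ is unipotent. By the Hamilton--Jacobi equation,
this path is generated by $f\circ\kappa_t$, where $\kappa_t$ is the inverse of
$z\mapsto z+\frac t2X_f(z)$. Fix a non-decreasing function $\chi$ on $[0,1]$,
equal to $0$ near $0$ and to $1$ near $1$. The one-periodic Hamiltonian
\begin{equation}
\label{eq:Htau}
H^\tau_\theta=\tau\chi'(\theta)\,f\circ\kappa_{\tau\chi(\theta)}
\end{equation}
has time-one map $\psi_\tau$.

We fix a chart at each $x$, taking $H=H^1$ in the unipotent case.

\begin{Definition}
The iterate $x^k$ is \emph{visible in degree} $j$ if there are a function $h$
and a number $y_0$, with $h'(y_0)=k$ and $h''(y_0)>0$, such that the circle
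$\{w=0,\,y=y_0\}$ is an isolated set of orbits of $h(y+H)$ with
$\HF^{\loc}_j\neq0$.
\end{Definition}

The next definition is the geometric one from \cite{Gi}, adapted to
hypersurfaces. The word ``maximum'' refers to the graph $y=-H$.

\begin{Definition}
\label{def:sdm}
The orbit $x$ is a \emph{symplectically degenerate maximum} if it has a chart,
inducing the standard framing, such that
\begin{itemize}
\item[(S1)] $H_\theta(w)>0$ for all $\theta$ and all $w\neq0$;
\item[(S2)] for each $k$ there is a linear symplectic map $B$ such that
$H_\theta(w)\leq\rho(Bw)/(2k)$ near $w=0$.
\end{itemize}
\end{Definition}

Finally, consider a Hamiltonian $G=G(\rho,y)$ in a chart inducing the standard
framing. Its orbits lie where $\partial_yG=k$ and either $\rho=0$ or
$l:=\partial_\rho G$ is an integer. For these orbits
\begin{equation}
\label{eq:toric}
\CA_G=kA(x)+ky+l\rho-G,\qquad \Delta=2ml.
\end{equation}
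If $\rho=0$, $l\notin\Z$ and $\partial_y^2G>0$, the circle of orbits is
Morse--Bott. Its local homology is then $\Z_2$ in each of the degrees
\begin{equation}
\label{eq:degrees}
m(2\lfloor l\rfloor+1)\quad\text{and}\quad m(2\lfloor l\rfloor+1)+1.
\end{equation}

\section{Proof of Theorem \ref{thm:primes}}
\label{sec:proof}

\subsection{Selectors and levels of Lipschitz type}
Let $G_*\in\CG$ and $v\in\HF_j^{<b}(G_*)$. For $G\geq G_*$ set
$$
d_v(G)=\inf\{c>b\mid c\notin\CS(G),\ v\text{ maps to zero in }\HF^{<c}(G)\}.
$$
By (F1), this number is finite, non-increasing in $G$, and $1$-Lipschitz in the
sup-norm. Moreover, the exact sequence shows that
\begin{equation}
\label{eq:jump}
\HF_{j+1}^{(c_1,c_2)}(G)\neq0\quad\text{if }b<c_1<d_v(G)<c_2
\text{ and }c_1,c_2\notin\CS(G).
\end{equation}
If $G_*<0$ on $D_e$, put
$$
d_v(e)=\inf\{d_v(G)\mid G\in\CG,\ G\geq G_*,\ G<0\text{ on }D_e\}.
$$
This is a non-decreasing function of $e$, defined on an open subinterval of
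$E$. We call $(G_*,b,v)$ a \emph{$k$-selector of degree $j$ at $e$} if $G_*<0$
on $D_e$ and $d_v(e)>b$. Adapting the terminology of \cite{HZ}, we say that a
regular value $e$ has \emph{Lipschitz type} if
$$
d_v(e+\delta)\leq d_v(e)+O(\delta)\quad\text{as }\delta\to0+
$$
for all $k\geq1$ and all $k$-selectors at $e$.

\begin{Lemma}
\label{lem:lip}
Almost every $e\in E$ has Lipschitz type.
\end{Lemma}

\begin{proof}
Take a countable subset of $\CG$ that is dense in the sup-norm. For each of its
elements $G_1$ and each $k$, take a countable dense set of numbers
$b_1\notin\CS(G_1)$. The classes $v_1\in\HF^{<b_1}(G_1)$ give countably many
monotone functions $d_{v_1}$. By the theorems of Lebesgue and Sard, almost
every $e$ is a regular value at which each of these functions, if defined
there, is differentiable.

Let $(G_*,b,v)$ be any selector at such a value $e$. Choose $G_1\geq G_*$,
negative on $D_e$, and $b_1\in(b,d_v(e))$ from the countable family. Let $v_1$
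be the image of $v$. For $G\geq G_1$ we have $d_{v_1}(G)=\max(b_1,d_v(G))$.
For $e'\geq e$ close to $e$, every function negative on $D_{e'}$ is dominated
by one that is negative there and is at least $G_1$. Hence
$d_v(e')=d_{v_1}(e')$ for such $e'$.
\end{proof}

From now on $e$ has Lipschitz type, $D=D_e$ and $\Sigma=\partial D$. We may
assume that $\Sigma$ carries only finitely many periodic orbits $x_i$ with
linking number one. Call $k$ \emph{deficient} if every periodic orbit on
$\Sigma$ with linking number $k$ is one of the $x_i^k$. The theorem rests on
four propositions.

\begin{Proposition}
\label{prop:spectral}
Let $k$ be deficient. For every $k$-selector of degree $j$ at $e$, there is an
orbit $x_i$ such that $d_v(e)=kA(x_i)$ and $x_i^k$ is visible in degree $j+1$.
\end{Proposition}

\begin{Proposition}
\label{prop:top}
For every $k\geq1$ there is a $k$-selector of degree $m$ at $e$.
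\end{Proposition}

\begin{Proposition}
\label{prop:detect}
If $x_i^k$ is visible in degree $m+1$ for infinitely many primes $k$, then
$x_i$ is a symplectically degenerate maximum.
\end{Proposition}

\begin{Proposition}
\label{prop:sdm}
Let $x$ be a symplectically degenerate maximum on $\Sigma$ and let $\eps>0$ be
small. For every sufficiently large $k$ there is a $k$-selector at $e$ with
$$
kA(x)<d_v(e)\leq kA(x)+3\eps.
$$
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{thm:primes}]
The number $k=1$ is deficient, so Propositions \ref{prop:spectral} and
\ref{prop:top} give (1). Suppose that infinitely many primes are deficient. By
the same propositions, one orbit $x=x_i$ has $x^k$ visible in degree $m+1$ for
infinitely many primes $k$. By Proposition \ref{prop:detect}, it is a
symplectically degenerate maximum. For each large deficient prime $k$,
Propositions \ref{prop:sdm} and \ref{prop:spectral} now give an index $i'$ with
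$$
0<A(x_{i'})-A(x)\leq3\eps/k.
$$
This is impossible for large $k$, because there are only finitely many orbits
$x_{i'}$. This proves (2).
\end{proof}

\subsection{Proof of Proposition \ref{prop:spectral}}
The Lipschitz condition does not depend on the thickening of $\Sigma$, and we
use this freedom to control the orbits on nearby levels. By a partition of
unity, choose a function $\phi$ with regular value zero and $\{\phi\leq0\}=D$.
We require that $\phi=y+H$ near each $x_i$ and that $\phi=F-e$ outside small
neighborhoods of these orbits. Put $d=d_v(e)$. We have
$\{\phi\leq\delta\}\subset D_{e+O(\delta)}$. Hence there is a constant $C$ such
that, for every small $\delta>0$, some $G_1\geq G_*$ satisfies
$$
G_1<0\text{ on }\{\phi\leq\delta\},\qquad d_v(G_1)\leq d+C\delta.
$$

Fix $\lambda>\max(2C,k)$. For small $\delta$, the only periodic orbits of
$X_\phi$ in $\{0\leq\phi\leq\delta\}$ with linking number $k$ and period at
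most $\lambda$ are the $y$-translates of the $x_i^k$. Indeed, by the
Arzel\`a--Ascoli theorem such an orbit is close to some $x_i^k$. It can then be
translated to $\Sigma$, where the deficiency of $k$ applies.

Choose $K\in\CG$ with $K\geq0$, $K>G_1$ and $K=0$ on $\{\phi\leq\delta\}$. Let
$\tilde\phi$ be equal to $\phi$ on $\{\phi\leq\delta\}$, at least $\delta$
elsewhere, and constant near $r=R$. Let $h$ vanish on $(-\infty,0]$, with
$h''>0$ on $(0,\delta/4)$ and $h'=\lambda$ on $[\delta/4,\infty)$. Set
$$
K_s=h(\tilde\phi-s)+K,\qquad 0\leq s\leq\delta/2.
$$
Since $K_s>G_1$ and $K_s=0$ on $D$, we have
\begin{equation}
\label{eq:squeeze}
b<d\leq d_v(K_s)\leq d+C\delta.
\end{equation}
The orbits of $K_s$ are of two kinds. In $\{\phi\leq\delta\}$ there is one
isolated circle of orbits for each $x_i$, located where $h'(y-s)=k$. Its action
is $kA(x_i)+O(\delta)$. In $\{\phi>\delta\}$ we have $K_s=K_0-\lambda s$, so
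the remaining actions lie in $\CS(K_0)+\lambda s$.

We now use the usual continuity argument for action selectors; cf.\
\cite{FGS}. Suppose that $d_v(K_s)-\lambda s\in\CS(K_0)$ for all $s$. This
function is continuous and $\CS(K_0)$ is nowhere dense, so the function is
constant. Then \eqref{eq:squeeze} gives $\lambda\delta/2\leq C\delta$, a
contradiction.

Hence for some $s$ only orbits of the first kind have action near $d_v(K_s)$.
By \eqref{eq:jump} and (F3), one of these circles has action $d_v(K_s)$ and
non-zero local homology in degree $j+1$. Thus some $x_i^k$ is visible in this
degree, and $kA(x_i)=d+O(\delta)$. Letting $\delta\to0$ completes the proof.
\qed

\subsection{Proof of Proposition \ref{prop:top}}
Choose $0<r_0<r_1<R$ with $\{r\leq2r_0\}\subset D\subset\{r\leq r_1\}$. Let
$\beta$ be equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with
$\beta''>0$ on $(0,\frac12)$ and $\beta''<0$ on $(\frac12,1)$. Consider
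$$
G_{N,a}=-1/N+N\beta\big(N(r-a)\big),\qquad a\in[r_0,r_1],\quad N\geq N_0.
$$
For large $N_0$, the derivative in $r$ equals $k$ at exactly two points. At the
first the function is convex, and the action $kr-G_{N,a}$ exceeds $kr_0$. At
the second it is concave, and the action is negative.

Put $G_*=G_{N_0,r_1}$ and $b=0$. By (F4) there is a non-zero class
$v\in\HF_m^{<0}(G_*)$. The functions $G_{N,a}$ increase as $N$ increases or $a$
decreases, and their spectra avoid $[0,kr_0]$. By (F1), therefore,
$d_v(G_{N,r_0})\geq kr_0$. Every $G\in\CG$ negative on $D$ is dominated by some
$G_{N,r_0}$. Hence $d_v(e)\geq kr_0>b$. \qed

\subsection{Proof of Proposition \ref{prop:detect}}
Write $x=x_i$. Along the circle of orbits, the linearized flow of $h(y+H)$ is
the sum of the linearized flow of $H$ for time $k$ and a shear in the
$(\theta,y)$-plane. Its mean index is thus $k\Delta(x)$, where $\Delta(x)$ is
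independent of $k$. By (F2), $0\leq k\Delta(x)\leq2m+2$ for infinitely many
$k$, and so $\Delta(x)=0$. The inequality in (F2) is then an equality. Hence
$d\psi(0)^k$ is unipotent for two different primes $k$, and therefore
$d\psi(0)$ is unipotent. The fixed chart is thus given by $H^1$. The mean index
in this chart is also zero, so the chart induces the standard framing.

Fix one of the primes $k$. Since $x$ is isolated, the origin is an isolated
critical point of $f$. We make three deformations, during each of which the
circle of orbits stays uniformly isolated.

First, deform $H^1$ to $H^\tau$ with $\tau>0$ small; see \eqref{eq:Htau}. As in
\cite{SS}, we have
$$
\psi_t^k(w)-w=\sum_{n=0}^{k-1}\big(\psi_t^n(\psi_t(w))-\psi_t^n(w)\big)
=\Big(\sum_{n=0}^{k-1}d\psi_t(0)^n+o(1)\Big)\big(\psi_t(w)-w\big)
$$
as $w\to0$, uniformly in $t$. The matrix is invertible, because $d\psi_t(0)$ is
unipotent. So, for $t>0$, the origin is the only $k$-periodic point of $\psi_t$
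in a fixed neighborhood.

Second, deform $H^\tau$ linearly to $\tau f$. The definition of $\kappa_t$
gives $|X_{f\circ\kappa_t}-X_f|\leq Ct|X_f|$ for small $t$. Each vector field
in the deformation therefore has the form $\tau a(\theta)X_f+O(\tau^2|X_f|)$,
where $a$ is bounded and has mean one. By Gronwall's inequality, its time-$k$
map moves $w$ by
$$
k\tau X_f(w)+O\big(\tau^2|X_f(w)|\big).
$$
For small $\tau$ this vanishes only at $w=0$.

Third, use the path $h(y+t\tau f)+(1-t)k\tau f$, with $t\in[0,1]$. On an orbit
near the circle we have $h'=k$ and $\dot w=k\tau X_f$, which forces $w=0$.

We arrive at the split Hamiltonian $h(y)+k\tau f(w)$, whose local homology in
degree $m+1$ is non-zero. By (F4), $f$ has a strict local minimum at the
origin.

It remains to choose the chart of Definition \ref{def:sdm}. Take a function
$g$, flat at the origin and positive elsewhere, such that
$g\leq f\circ\kappa_t$ for all $t\in[0,1]$. Let $\varphi_g^t$ be its flow. The
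path $\varphi_g^{\theta-\chi(\theta)}\circ\psi_{\chi(\theta)}$ ends at $\psi$
and is generated by the one-periodic Hamiltonian
$$
H_\theta=(1-\chi'(\theta))\,g+H^1_\theta\circ\varphi_g^{\chi(\theta)-\theta}
\ \geq\ g.
$$
This gives (S1). Since $g$ is flat, $H$ and $H^1$ have the same Hessian at the
origin, and the framing is again standard. By the Jacobson--Morozov theorem, a
linear symplectic change of coordinates makes the nilpotent matrix $dX_f(0)$
arbitrarily small. By \eqref{eq:Htau}, the Hessian of $H_\theta$ at the origin
then becomes arbitrarily small, uniformly in $\theta$. This gives (S2). \qed

\subsection{Proof of Proposition \ref{prop:sdm}}
Put $c=kA(x)$. We construct a Hamiltonian $G_-$, non-positive on $D$, with a
class that is born at $c$ and dies by $c+2\eps$. We then show that this class
survives to a level $c+\delta$ for all larger Hamiltonians negative on $D$. We
may assume that the chart contains $\{\rho\leq5\eps,\ |y|\leq\eta\}$ for some
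$\eta>0$.

\subsubsection{The function $G_-$}
By (S1), there are a number $k_0$ and a convex function $\Phi$ such that
$$
\Phi(0)=\Phi'(0)=0,\qquad \Phi'>0\text{ on }(0,\infty),\qquad
\Phi'=\tfrac32\text{ on }[\eps,\infty),
$$
and $\Phi(\rho)\leq k_0H_\theta$ for $\rho\leq5\eps$. Let
$k>\max(k_0,15\eps/\eta)$. Choose $c_0>0$ and $p_1>0$ with
$c_0+kp_1<\eps/4$, and a function $h\geq-c_0$ with the following properties:
\begin{itemize}
\item $h=-c_0$ outside $(-\eta/2,\eta/2)$, and $h$ is non-decreasing on
$(-\infty,p_1]$;
\item $h'>k$ on $(0,p_1)$, and $h'<k$ outside $[0,p_1]$;
\item $h(0)=0$, $h''(0)>0$ and $h(p_1)=3\eps$.
\end{itemize}
Let $\zeta$ be non-increasing, equal to $1$ on $[0,4\eps]$ and to $0$ near
$5\eps$. Define
$$
G_-=\zeta(\rho)\big(h(p)+c_0\big)-c_0,\qquad p=y+\Phi(\rho)/k,
$$
and extend it by $-c_0$. At points of $D$ with $\rho\leq5\eps$ we have
$p\leq0$. Hence $G_-\leq0$ on $D$.

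\subsubsection{The Floer homology of $G_-$}
Let $\Phi_1$ be the affine function that agrees with $\Phi$ on $[\eps,\infty)$.
We examine the orbits of $G_-$ with $\Phi$ replaced by
$\Phi_t=(1-t)\Phi+t\Phi_1$, for any $t\in[0,1]$. On an orbit, $\zeta h'(p)=k$,
and so $p\in[0,p_1]$. By \eqref{eq:toric},
$$
l=\Phi_t'+\zeta'\cdot(h+c_0),\qquad \CA-c=l\rho-\Phi_t+kp-G_-.
$$
Convexity gives $0\leq\rho\Phi_t'-\Phi_t\leq3\eps/2$. There are three cases.
\begin{itemize}
\item If $\rho\geq4\eps$, then the integer $l$ is at most one, and
$\Phi_t\geq\frac32(\rho-\eps)\geq\rho+\eps/2$. Hence $\CA-c<-\eps/4$.
\item If $\rho<4\eps$ and $p=p_1$, then
$\CA-c\leq3\eps/2+\eps/4-3\eps<-\eps/4$.
\item If $\rho<4\eps$ and $p=0$, then
$\CA-c=\rho\Phi_t'-\Phi_t\in[0,3\eps/2]$.
\end{itemize}
For $0<\nu<\eps/4$, the homology in the interval $(c-\nu,c+2\eps)$ is therefore
independent of $t$. For $t=1$ this interval contains a single circle of orbits,
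with $\rho=0$ and $l=3/2$. By \eqref{eq:degrees} its degrees are $3m$ and
$3m+1$, and both exceed $m+1$. Consequently,
\begin{equation}
\label{eq:vanish}
\HF_{m+1}^{(c-\nu,c+2\eps)}(G_-)=0.
\end{equation}
For $t=0$, the orbits in the third case are the circle $X=\{w=0,\,y=0\}$, with
action $c$, and the orbits with $\Phi'=1$, which share one action greater than
$c$. Thus, for small $\nu$,
\begin{equation}
\label{eq:local}
\HF^{(c-\nu,c+\nu)}(G_-)=\HF^{\loc}(G_-,X).
\end{equation}

\subsubsection{The functions $G_+$}
Take $B$ from (S2), and put
$$
\tilde\rho(w)=\rho(Bw),\qquad \tilde p=y+\tilde\rho/(2k).
$$
Fix $\delta\in(0,\eps)$ so small that $\CS(G_-)$ avoids $(c,c+\delta]$, and so
that $\rho<\eps$ and $H_\theta\leq\tilde\rho/(2k)$ on
$\{\tilde\rho\leq3\delta\}$. On this set $p\leq\tilde p$, and
$$
Y=\{\tilde p=0,\ \tilde\rho\leq2\delta\}\subset D.
$$
Let $q\geq0$ be a convex function on $[0,\infty)$ that vanishes exactly on
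$[0,2\delta]$.

Now let $G\in\CG$ be any function negative on $D$. Note that $\delta$ does not
depend on $G$. Take $C>\max(\sup G,\sup G_-,11\delta)$, and a non-decreasing
function $T$ that is the identity on $(-\infty,C]$ and is constant on
$[C+1,\infty)$. Define
$$
G_+=T(\Theta),\qquad \Theta=k\tilde p+N\big(\tilde p^{\,2}+q(\tilde\rho)\big).
$$
As $N\to\infty$, the set $\{\Theta\leq C+1\}$ shrinks to $Y$. So for large $N$
the function $G_+$ extends by a constant to an element of $\CG$.

For large $N$ we have $G_+\geq G$ and $G_+\geq G_-$. This needs checking only
on $\{\Theta\leq C\}$. There $\Theta\geq-k^2/(4N)>G$, since $G$ is negative on
the compact set $Y$. Also,
$$
G_-=h(p)\leq h(\tilde p)\leq k\tilde p+N\tilde p^{\,2}\leq\Theta.
$$

Consider the orbits of $G_+$, using \eqref{eq:toric} with $\tilde\rho$ in place
of $\rho$. Where $\Theta\leq C$, they satisfy $\tilde p=0$ and $l=\frac12+Nq'$.
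Apart from $X$, they have $Nq'\geq\frac12$, and convexity gives
$$
\CA-c=N(\tilde\rho q'-q)\geq2\delta Nq'\geq\delta.
$$
Where $\Theta>C$, we have $\CA-c\leq2\delta+l\tilde\rho-C$ and
$\tilde\rho\leq3\delta$, so $\CA<c$ if $l\leq3$. Hence every orbit with action
in $(c,c+\delta)$ has mean index greater than $6m$, which exceeds $2m+3$. By
(F2), there is no homology of degree $m+2$ in any subinterval of
$(c,c+\delta)$. Therefore
\begin{equation}
\label{eq:inject}
\HF^{<c_1}_{m+1}(G_+)\to\HF^{<c_2}_{m+1}(G_+)\ \text{ is injective for }\
c<c_1<c_2<c+\delta.
\end{equation}

\subsubsection{The homotopy from $G_-$ to $G_+$}
Along the increasing path $(1-t)G_-+tG_+$, the circle $X$ consists of orbits
with action $c$. We claim that it is uniformly isolated. The Hamiltonians do
not depend on $\theta$. Thus $y$ is conserved, and $w$ follows an autonomous
flow. In the coordinates $Bw$, the Hessian in $w$ has norm at most $\pi$ on
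$X$, and hence norm less than $2\pi$ nearby. By Yorke's estimate, \cite{Yo}, a
vector field with Lipschitz constant less than $2\pi$ has no non-constant
one-periodic orbits. So $w$ is constant on every orbit near $X$. The radial
derivative in $w$ is positive for $w\neq0$, and so $w=0$. Finally, the second
derivative in $y$ is positive, and so $y=0$. This proves the claim.

For $G_+$ the circle $X$ has $l=1/2$. By (F3) and \eqref{eq:degrees},
$$
\HF_{m+1}^{\loc}(G_-,X)\cong\HF_{m+1}^{\loc}(G_+,X)=\Z_2.
$$
By \eqref{eq:vanish} and \eqref{eq:local}, the generator is the boundary of a
class in $\HF_{m+2}^{(c+\nu,c+2\eps)}(G_-)$. Let
$v\in\HF_{m+1}^{<c+\nu}(G_-)$ be the boundary of the same class. This last
group does not depend on $\nu\in(0,\delta]$, and $v$ is chosen independently of
$G$. The class $v$ projects to the generator of the local homology, and it
vanishes in $\HF^{<c+2\eps}(G_-)$. By (F3), its image in $\HF^{<c+\nu}(G_+)$ is
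non-zero for small $\nu$. By \eqref{eq:inject}, the image stays non-zero at all
levels below $c+\delta$.

Set $G_*=G_--\delta/4$ and $b=c+\delta/2$. Then $G_*<0$ on $D$, and we may
regard $v$ as an element of $\HF^{<b}(G_*)=\HF^{<c+\delta/4}(G_-)$. Every
$G\geq G_*$ negative on $D$ satisfies $d_v(G)\geq d_v(G_+)\geq c+\delta$. Hence
$$
b<c+\delta\leq d_v(e)\leq d_v(G_*)\leq c+3\eps.
$$
This proves Proposition \ref{prop:sdm}, and with it Theorems \ref{thm:primes}
and \ref{thm:main}. \qed

\section{Construction of the counterexample}
\label{sec:example}

We prove Proposition \ref{prop:example}. The construction combines the mirror
symmetry of Wilson's plug, \cite{Wi}, with Zehnder's tori, \cite{Ze}. Let
$s\colon M\to S^1$ be one of the angular coordinates, and let $V$ be the
constant vector field with $i_V\sigma=-ds$. For $m\geq2$ we can choose $\sigma$
so that $V$ has no closed orbits. For $a>0$ put $\eps=a/100$ and
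$$
p=\frac{r-a}{\eps}-\cos2\pi s,\qquad
\Psi_a=p^3+(\cos^22\pi\theta+\sin^22\pi s)\,p+\sin2\pi s\,\sin2\pi\theta.
$$
The function $\Psi_a$ is strictly increasing in $r$. The derivative
$\partial_r\Psi_a$ vanishes only where $p=\cos2\pi\theta=\sin2\pi s=0$, and
there $\partial_s\Psi_a=\pm2\pi$. Hence $\{\Psi_a=0\}$ is a regular level. The
flow preserves $s$, and its component along $M$ is $(\partial_s\Psi_a)V$.

Where $\sin2\pi s\neq0$, the level is a smooth graph $r=r(s,\theta)$ on which
$p$ is odd in $\theta$. During one revolution in $\theta$, an orbit is
displaced along $M$ by
$$
-\Big(\partial_s\int_0^1r(s,\theta)\,d\theta\Big)V
=2\pi\eps\sin(2\pi s)\,V\neq0.
$$
Where $\sin2\pi s=0$, we have $p=0$ and $\dot\theta=\eps^{-1}\cos^22\pi\theta$.
A periodic orbit there must have $\cos2\pi\theta=0$, and it then moves with
constant velocity $\pm2\pi V$. In both cases a periodic orbit is
non-contractible, and it can exist only if $V$ has closed orbits.

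Let $\beta$ be non-decreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on
$[1,\infty)$, with $\beta'(0)>0$. Put $a_j=2^{-j}$. The sets
$\{|\Psi_{a_j}|\leq1\}$ lie in the disjoint shells $|r-a_j|\leq3a_j/100$. If
the numbers $b_j>0$ decrease fast enough, then
$$
F=\sum_{j\geq1}b_j\,\beta(\Psi_{a_j})
$$
is smooth on $W$ and vanishes exactly on $M\times0$. The numbers
$e_j=b_j\beta(0)+\sum_{i>j}b_i$ are regular values tending to zero, and
$\{F=e_j\}=\{\Psi_{a_j}=0\}$. This proves Proposition \ref{prop:example}. \qed

\end{document}
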